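\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theoremIntro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HNC}{\mathbb{H}^{n}_{\C}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\PO}{\mathrm{PO}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\rmax}{\operatorname{\widetilde{max}}}
\DeclareMathOperator{\tr}{tr}

\title{Quotients of the ball with critical exponent less than two are Stein}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
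We prove a conjecture of Dey and Kapovich: the quotient of the unit ball $\HNC$ by any discrete torsion-free subgroup $\Gamma$ of $\PU(n,1)$ with critical exponent $\delta(\Gamma)<2$ is a Stein manifold. No finiteness assumption is made on $\Gamma$. More generally, $\HNC/\Gamma$ is $q$-complete when $\delta(\Gamma)<q+1$, and this bound is optimal for every $q<n$. In the larger range $\delta(\Gamma)<2q$, we characterize the $q$-complete quotients in terms of parabolic subgroups. We also answer a question of Chen by showing that all discrete torsion-free subgroups of $\PO(n,1)$ give Stein quotients.
\end{abstract}

This article is concerned with the function theory of the manifolds $\HNC/\Gamma$, where $\HNC$ is the unit ball of $\C^n$ and $\Gamma<\PU(n,1)$ is discrete and torsion-free. We give the ball its complex hyperbolic distance $d$, scaled so that sectional curvatures range over $[-4,-1]$, and we fix a base point $o$. The \textit{critical exponent} of $\Gamma$ is
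\begin{equation*}
\delta(\Gamma):=\inf\Big\{s>0 \ \Big|\ \sum_{\gamma\in\Gamma}e^{-sd(o,\gamma o)}<\infty\Big\}.
\end{equation*}
The following statement was proved by Dey and Kapovich \cite{DK} for convex-cocompact groups, and by Sarem \cite{Sar} for geometrically finite groups.

\begin{conjecture*}[\cite{DK}]
Every discrete torsion-free group $\Gamma<\PU(n,1)$ with $\delta(\Gamma)<2$ has a Stein quotient $\HNC/\Gamma$.
\end{conjecture*}

Our main result establishes the conjecture in full. It removes geometric finiteness from both cases of \cite[Theorem 1-(b)]{Sar}, and applies to infinitely generated groups as well.

\begin{theoremIntro}\label{thm-stein}
For a discrete torsion-free subgroup $\Gamma$ of $\PU(n,1)$, each of the following conditions implies that $\HNC/\Gamma$ is a Stein manifold.
\begin{enumerate}[label=(\alph*)]
\item The critical exponent of $\Gamma$ is less than $2$.
\item Some totally real, totally geodesic submanifold of $\HNC$ is $\Gamma$-invariant.
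\end{enumerate}
\end{theoremIntro}

Point (b) covers all discrete torsion-free subgroups of $\PO(n,1)$, and so answers a question of Chen \cite{Che13} recalled in \cite{Sar}.

Point (a) is the first case of a result on larger critical exponents. A complex manifold of dimension $n$ is \textit{$q$-complete} if it has a smooth exhaustion function whose Levi form has at least $n-q+1$ positive eigenvalues everywhere. The $1$-complete manifolds are the Stein manifolds \cite{Gra}, and on a $q$-complete manifold the cohomology of every coherent sheaf vanishes in degrees $\ge q$ \cite{AG}. The translation vectors of a discrete parabolic group $P$ span a real subspace $W$ of $\C^{n-1}$, see Subsection \ref{ss-rank}. We call $r(P):=\dim_{\C}(W\cap iW)$ the \textit{complex rank} of $P$. It vanishes when $P$ is virtually Abelian.

\begin{theoremIntro}\label{thm-q}
Let $\Gamma<\PU(n,1)$ be discrete and torsion-free, and let $q\in\{1,\dots,n\}$.
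\begin{enumerate}[label=(\alph*)]
\item Assume that $\delta(\Gamma)<2q$. Then $\HNC/\Gamma$ is $q$-complete if and only if $r(P)<q$ for every parabolic subgroup $P<\Gamma$.
\item If $\delta(\Gamma)<q+1$, then $\HNC/\Gamma$ is $q$-complete.
\end{enumerate}
\end{theoremIntro}

The constant $2q$ is optimal for all $q$, and the constant $q+1$ is optimal for all $q<n$, as the examples of Subsection \ref{ss-examples} show.

When $\delta(\Gamma)<2$, the series $u(x)=\sum_\gamma\cosh^{-2}d(x,\gamma o)$ converges and $1/u$ is strictly plurisubharmonic on $\HNC/\Gamma$. The difficulty is that $u$ need not tend to $0$ at infinity. Indeed, the definition of the critical exponent controls the counting function
\begin{equation*}
N(x,R):=\#\{\gamma\in\Gamma\mid d(x,\gamma o)\le R\}
\end{equation*}
only up to a constant depending on $x$. The main new ingredient of this article says that the constant is uniform outside a region whose components have elementary stabilizers. Here a discrete torsion-free group is called \textit{elementary} if it is trivial, parabolic, or generated by one hyperbolic isometry.

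\begin{theoremIntro}\label{thm-count}
Let $X$ be a Hadamard manifold with sectional curvatures in $[-b^2,-1]$ for some $b\ge1$, let $o\in X$, and let $\Gamma$ be a discrete torsion-free group of isometries of $X$. For every $\sigma>\delta(\Gamma)$, there are a continuous $\Gamma$-invariant function $H:X\to[1,\infty)$ and positive constants $A,C$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item For all $x\in X$ and $R\ge0$, we have $N(x,R)\le C\sqrt{H(x)}\,e^{\sigma R}$.
\item Every connected component of $\{H>A\}$ has an elementary stabilizer in $\Gamma$.
\end{enumerate}
\end{theoremIntro}

By (a), the function $1/u$ is proper on the parts of the quotient where $H$ is bounded. By (b), each remaining piece embeds in the quotient of the ball by an elementary group, on which we construct an exhaustion directly. A maximum of these functions then gives an exhaustion of $\HNC/\Gamma$. This last step needs no estimate that is uniform over the pieces, so there may be infinitely many of them.

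Let us compare these results with earlier work. Besides the geometrically finite case, Sarem proved the conjecture for groups whose Patterson--Sullivan measure has subexponential growth \cite[Corollary 1.4]{Sar}. Lemma \ref{lem-potential} below uses the idea of that proof, which is to correct a distance-like function by a uniformly plurisubharmonic one. Treating the cusps separately from the rest of the manifold is the strategy of \cite{Che13} and \cite[Theorem 4]{Sar}. Stein parabolic quotients were characterized by Miebach \cite{Mie} in the unipotent case and by Sarem \cite[Theorem 2.2]{Sar} in general, and Section \ref{sec-parabolic} extends their criterion to all $q$. For cocompact real Fuchsian groups in $\PU(2,1)$, Theorem \ref{thm-stein}-(b) goes back to Burns and Shnider \cite{BS}. Finally, Connell, McReynolds and Wang \cite{CMW} showed that $\HNC/\Gamma$ has no compact subvariety of dimension $q$ when $\delta(\Gamma)<2q$. Theorem \ref{thm-q}-(a) determines when this can be strengthened to $q$-completeness.

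The series $u$ is used in \cite{DK}, and already in the preprint \cite{Che08}. Theorem 1 of that preprint, which predates the conjecture, asserts that the quotient is Stein whenever $u$ converges, but its proof has a gap. It takes the image of a ball $\{|z|<t\}$ in the quotient to be locally Stein, and this can fail where the image overlaps itself. In fact the argument uses its hypothesis only to produce a strictly plurisubharmonic function, so it would apply equally to the non-Stein parabolic quotients of Subsection \ref{ss-examples}.

The plan is the following. Section \ref{sec-exhaustion} contains the tools for building exhaustion functions and the proof of Theorem \ref{thm-stein}-(b). Parabolic groups are studied in Section \ref{sec-parabolic}. Section \ref{sec-count}, which can be read on its own, is devoted to Theorem \ref{thm-count}. Theorems \ref{thm-q} and \ref{thm-stein}-(a) are deduced in Section \ref{sec-proof}.

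\tableofcontents

\section{Exhaustion functions on quotients of the ball}\label{sec-exhaustion}

We first introduce a class of functions that can be glued together. We then compute the Levi form of Poincar\'e series and deduce Theorem \ref{thm-stein}-(b). Throughout, $q$ is an integer between $1$ and $n$.

\subsection{Generalities on $q$-complete manifolds}

Let $M$ be a Hermitian manifold of dimension $n$. The Levi form of a smooth function $\phi:M\to\R$ is
\begin{equation*}
L\phi(v):=\sum_{j,k}\frac{\partial^2\phi}{\partial z_j\partial\bar z_k}v_j\bar v_k.
\end{equation*}
We write $\tr_q\phi$ for the sum of its $q$ smallest eigenvalues with respect to the metric. This is also the minimum of the traces of $L\phi$ on the complex $q$-dimensional subspaces of the tangent space. We say that $\phi$ is \textit{$q$-subharmonic} if $\tr_q\phi\ge0$, and \textit{strictly $q$-subharmonic} if $\tr_q\phi>0$; this is a classical notion, see for instance \cite{Wu}. For $q=1$ these are the plurisubharmonic and strictly plurisubharmonic functions. If $\tr_q\phi>0$, then the $q$-th smallest eigenvalue is positive. Hence a manifold with a strictly $q$-subharmonic exhaustion is $q$-complete, and it is Stein if $q=1$ by Grauert's theorem \cite{Gra}.

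If $F$ is a smooth convex function, nondecreasing in each variable, the chain rule gives
\begin{equation}\label{eq-chain}
\tr_q F(\phi_1,\phi_2)\ge \partial_1F\cdot\tr_q\phi_1+\partial_2F\cdot\tr_q\phi_2.
\end{equation}
Fix a smooth convex function $\lambda:\R\to\R$ with $\lambda(t)=|t|$ for $|t|\ge1$, and define the regularized maximum
\begin{equation*}
\rmax(a,b):=\tfrac12\big(a+b+\lambda(a-b)\big).
\end{equation*}
We have $\rmax(a,b)\ge\max(a,b)$, with equality when $|a-b|\ge1$. This function is convex, and its partial derivatives are nonnegative with sum $1$. By \eqref{eq-chain}, it preserves both $q$-subharmonicity and strict $q$-subharmonicity.

A continuous function $\phi$ is said to \textit{exhaust} a closed set $Z$ if $Z\cap\{\phi\le c\}$ is compact for all $c\in\R$.

\begin{lemma}\label{lem-glue}
Let $H:M\to\R$ be continuous and let $A>0$. Let $f:M\to(0,\infty)$ and $\psi:\{H>A\}\to\R$ be strictly $q$-subharmonic. If $f$ exhausts $\{H\le3A\}$ and $\psi$ exhausts $\{H\ge2A\}$, then $M$ has a strictly $q$-subharmonic exhaustion.
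\end{lemma}

\begin{proof}
Set $Z:=\{2A\le H\le3A\}$. For each $t$, the function $\psi$ is bounded on the compact set $Z\cap\{f\le t\}$. We can therefore find a smooth convex function $\chi:[0,\infty)\to[0,\infty)$ with $\chi'\ge1$ and $\chi\circ f\ge\psi+1$ on $Z$. Define
\begin{equation*}
\Phi:=\begin{cases}\chi\circ f&\text{on }\{H<3A\},\\ \rmax(\chi\circ f,\psi)&\text{on }\{H>2A\}.\end{cases}
\end{equation*}
The two formulas agree on the overlap, so $\Phi$ is smooth, and it is strictly $q$-subharmonic by \eqref{eq-chain}. We have $\Phi\ge f$ on $M$ and $\Phi\ge\psi$ on $\{H>2A\}$. Thus each sublevel set of $\Phi$ lies in the union of two compact sets.
\end{proof}

\subsection{Poincar\'e series}

Let $\Gamma<\PU(n,1)$ be discrete and torsion-free. We identify $\Gamma$-invariant functions on $\HNC$ with functions on $\HNC/\Gamma$. Writing $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for the Euclidean Hermitian product and norm, the metric and the distance of the ball are given by
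\begin{equation}\label{eq-ball}
\|v\|^2=\frac{|v|^2}{1-|z|^2}+\frac{|\langle v,z\rangle|^2}{(1-|z|^2)^2},\qquad
\cosh^{-2}d(z,p)=\frac{(1-|z|^2)(1-|p|^2)}{|1-\langle z,p\rangle|^2}.
\end{equation}
For an integer $k$ with $2k>\delta(\Gamma)$, set
\begin{equation*}
u_k(x):=\sum_{\gamma\in\Gamma}\cosh^{-2k}d(x,\gamma o).
\end{equation*}
By \eqref{eq-ball}, on a compact subset of the ball, each derivative of the term indexed by $\gamma$ is $O((1-|\gamma o|^2)^k)=O(e^{-2kd(o,\gamma o)})$. So $u_k$ is a smooth positive $\Gamma$-invariant function, and it can be differentiated term by term.

Suppose that, at some point $x$, we have $N(x,R)\le Be^{\sigma R}$ for all $R\ge0$, where $\sigma<2k$. Since $N(x,R)=0$ for $R<d(x,\Gamma o)$, we get
\begin{equation}\label{eq-decay}
u_k(x)\le 2k\,4^k\int_{d(x,\Gamma o)}^\infty N(x,R)e^{-2kR}\,dR\le\frac{2k\,4^kB}{2k-\sigma}\,e^{-(2k-\sigma)d(x,\Gamma o)}.
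\end{equation}

\begin{lemma}\label{lem-series}
\begin{enumerate}[label=(\alph*)]
\item If $\delta(\Gamma)<2q$, then $1/u_q$ is strictly $q$-subharmonic.
\item For every $\Gamma$, the function $g:=-\log u_{n+1}$ is a well-defined exhaustion of $\HNC/\Gamma$, and $Lg\ge-n(n+1)\|\cdot\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p\in\HNC$ and $\varphi:=2\log\cosh d(\cdot,p)$. Then $L\varphi(v)=\|v\|^2$, and $|\partial\varphi(v)|<\|v\|$ for $v\ne0$. By homogeneity it suffices to check this for $p=0$, where $\varphi=-\log(1-|z|^2)$ and both facts follow from \eqref{eq-ball}. Consequently
\begin{equation}\label{eq-levi}
L(-e^{-k\varphi})(v)=ke^{-k\varphi}\big(\|v\|^2-k|\partial\varphi(v)|^2\big).
\end{equation}
The form $|\partial\varphi|^2$ has rank at most one, so its trace on any complex subspace is less than $1$. For $k=q$, the form \eqref{eq-levi} therefore has positive trace on every $q$-dimensional subspace. Summing over $p\in\Gamma o$ shows that $-u_q$ is strictly $q$-subharmonic. Since $t\mapsto-1/t$ is convex with positive derivative on $(-\infty,0)$, we obtain (a).

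The points $\gamma o$ are the centers of disjoint balls of a fixed radius, and the volume of a ball of radius $R$ is proportional to $\sinh^{2n}R$. Hence $N(x,R)\le Be^{2nR}$ with $B$ independent of $x$. Thus $u_{n+1}$ converges, and \eqref{eq-decay} shows that $g$ is an exhaustion. Finally, \eqref{eq-levi} yields
\begin{equation*}
Lg\ge\frac{L(-u_{n+1})}{u_{n+1}}\ge-n(n+1)\|\cdot\|^2.\qedhere
\end{equation*}
\end{proof}

\begin{lemma}\label{lem-potential}
Assume that there is a smooth $\Gamma$-invariant function $\phi:\HNC\to[0,\infty)$ with $\tr_q\phi\ge1$. Then $\HNC/\Gamma$ has a strictly $q$-subharmonic exhaustion.
\end{lemma}

\begin{proof}
Take $g+c\phi$, with $g$ as in Lemma \ref{lem-series} and $c>qn(n+1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-stein}-(b)}

Theorem \ref{thm-stein}-(b) is the case $q=1$ of the next proposition.

\begin{proposition}\label{prop-real}
If $\Gamma$ preserves a totally real, totally geodesic submanifold of $\HNC$, then $\HNC/\Gamma$ has a strictly $q$-subharmonic exhaustion for every $q$.
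\end{proposition}

\begin{proof}
After a conjugation, $\Gamma$ preserves $\HNC\cap(\R^k\times\{0\})$ for some $k\le n$. The stabilizer of this submanifold is the image of $\mathrm{O}(k,1)\times\mathrm{U}(n-k)$ in $\PU(n,1)$. In homogeneous coordinates $z_j=Z_j/Z_0$, consider
\begin{equation*}
\phi:=\log\frac{|Z_0^2-Z_1^2-\dots-Z_k^2|}{|Z_0|^2-|Z_1|^2-\dots-|Z_n|^2}=\log\frac{|1-z_1^2-\dots-z_k^2|}{1-|z|^2}.
\end{equation*}
The first expression shows that $\phi$ is $\Gamma$-invariant. In the second one, the numerator is at least $1-|z|^2>0$. So $\phi\ge0$, and the logarithm of the numerator is pluriharmonic. It follows that $L\phi=\|\cdot\|^2$, and Lemma \ref{lem-potential} applies.
\end{proof}

A real geodesic is totally real. The proposition thus covers the trivial group and the groups generated by one hyperbolic isometry.

\section{Parabolic subgroups and $q$-completeness}\label{sec-parabolic}

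In this section we define the complex rank of a parabolic group and compare it with the critical exponent. We then show that it determines the values of $q$ for which the quotient is $q$-complete, and we end with examples.

\subsection{The complex rank of a parabolic group}\label{ss-rank}

We use the Siegel model
\begin{equation*}
\HNC\simeq\{(w,z)\in\C\times\C^{n-1}\mid h>0\},\qquad h:=\Im w-|z|^2,
\end{equation*}
with base point $o=(i,0)$. For a tangent vector $v=(v_0,v')$ at $(w,z)$, we have
\begin{equation}\label{eq-siegel}
\|v\|^2=L(-\log h)(v)=\frac{|v'|^2}{h}+\frac{|\partial h(v)|^2}{h^2},\qquad
\cosh d\big(o,(w,z)\big)=\frac{|w+i|}{2\sqrt h}.
\end{equation}
A nontrivial subgroup of $\PU(n,1)$ is \textit{parabolic} if it fixes a boundary point and has no hyperbolic element. Let $P$ be such a group, discrete and torsion-free. After a conjugation, its elements have the form
\begin{equation*}
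(T,b,c):(w,z)\longmapsto\big(w+c+2i\langle Tz,b\rangle+i|b|^2,\ Tz+b\big),
\end{equation*}
where $T\in\mathrm{U}(n-1)$, $b\in\C^{n-1}$ and $c\in\R$. These maps preserve $h$.

For $\gamma=(T,b,c)$, let $\Pi(\gamma)$ be the Euclidean isometry $z\mapsto Tz+b$. Its \textit{translation vector} is $\tau(\gamma):=\lim_{k\to\infty}\frac1k\Pi(\gamma)^k(0)$, which is the orthogonal projection of $b$ on $\ker(T-\Id)$. We set
\begin{equation*}
W:=\operatorname{Span}_{\R}\{\tau(\gamma)\mid\gamma\in P\},\qquad r(P):=\dim_\C(W\cap iW).
\end{equation*}
Another choice of the conjugation changes $W$ by a unitary map, so $r(P)$ is well defined. Since $\tau(\gamma^k)=k\tau(\gamma)$, passing to a finite-index subgroup does not change $W$.

We will use a normal form taken from the proof of \cite[Theorem 2.2]{Sar}. By \cite[Lemma 2.1]{Sar}, $P$ has a finite-index subgroup $P_1$ such that $\Pi(P_1)$ is Abelian. Diagonalize the linear parts of $\Pi(P_1)$ in a common orthonormal basis. On each coordinate, $\Pi(P_1)$ acts by an Abelian group of affine maps of $\C$, which either consists of translations or has a fixed point. Conjugating by an element $(\Id,b,0)$, we move these fixed points to $0$. After this, every $\gamma=(T,b,c)\in P_1$ satisfies
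\begin{equation}\label{eq-normal}
b=\tau(\gamma)\in W\qquad\text{and}\qquad T|_W=\Id.
\end{equation}
In particular $P_1$ preserves the set $\Sigma:=\{h=1,\ z\in W\}$.

\begin{lemma}\label{lem-rank}
Assume that $r(P)\ge1$. Then some commutator of elements of $P_1$ is a nontrivial translation $\gamma_0=(\Id,0,c_0)$, the action of $P_1$ on $\Sigma$ is cocompact, and $\delta(P)\ge r(P)+1$.
\end{lemma}

\begin{proof}
In the coordinates $(z,a)=(z,\Re w)\in W\times\R$ on $\Sigma$, an element $(T,b,c)$ of $P_1$ acts by
\begin{equation}\label{eq-action}
(z,a)\longmapsto\big(z+b,\ a+c-2\Im\langle z,b\rangle\big).
\end{equation}
Choose $\gamma_1,\dots,\gamma_k\in P_1$ whose translation vectors $b_1,\dots,b_k$ form a real basis of $W$. As $W$ contains a complex line, we have $\Im\langle b_j,b_l\rangle\ne0$ for some $j,l$. By \eqref{eq-action}, $\gamma_j$ and $\gamma_l$ do not commute. Their commutator $\gamma_0$ lies in the kernel of $\Pi$, so it has the required form. Given a point of $\Sigma$, we can bring $z$ into a fixed parallelepiped using $\gamma_1,\dots,\gamma_k$, and then $a$ into a fixed interval using $\gamma_0$. This proves cocompactness.

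For an integer $R\ge1$, the $R^{k+2}$ elements
\begin{equation*}
\gamma_0^{l_0}\gamma_1^{l_1}\cdots\gamma_k^{l_k},\qquad 0\le l_0<R^2,\quad 0\le l_1,\dots,l_k<R,
\end{equation*}
are distinct. By \eqref{eq-action}, they send $o$ to points of $\Sigma$ with $|z|=O(R)$ and $|w|=O(R^2)$. By \eqref{eq-siegel}, these points are within distance $2\log R+O(1)$ of $o$. Hence $\delta(P)\ge\frac{k+2}2\ge r(P)+1$.
\end{proof}

If $P$ is virtually Abelian, we may take $P_1$ Abelian, and the lemma shows that $r(P)=0$.

\subsection{A characterization of $q$-complete parabolic quotients}

The next two propositions show in particular that $\HNC/P$ is $q$-complete if and only if $r(P)<q$.

\begin{proposition}\label{prop-parabolic}
Let $P<\PU(n,1)$ be a discrete torsion-free parabolic group with $r(P)<q$. Then $\HNC/P$ has a strictly $q$-subharmonic exhaustion.
\end{proposition}

\begin{proof}
We construct a function to which Lemma \ref{lem-potential} applies. Let $\pi$ be the projection of $\C^{n-1}$ onto the real orthogonal complement of $W$, and set $\rho:=|\pi z|^2$. This function is plurisubharmonic, and it is $P_1$-invariant by \eqref{eq-normal}. We have
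\begin{equation*}
L\rho(v)=Q(v'):=\tfrac12\big(|\pi v'|^2+|\pi(iv')|^2\big),\qquad|\partial\rho(v)|^2\le2\rho|v'|^2.
\end{equation*}
The Hermitian form $Q$ on $\C^{n-1}$ is nonnegative with kernel $W\cap iW$. Choose $\beta>0$ such that the nonzero eigenvalues of $\beta Q$ are at least $q+1$, and set
\begin{equation*}
\theta_0:=(h+\beta\rho)^{q+1},\qquad t:=\rho/h.
\end{equation*}

\underline{Step 1.} There is $t_0>0$ such that $\theta_0$ is $q$-subharmonic on $\{t<2t_0\}$.

By \eqref{eq-siegel}, the map $v\mapsto(\eta,\nu):=(\partial h(v)/h,\ v'/\sqrt h)$ identifies each tangent space unitarily with $\C\times\C^{n-1}$. Since $Lh(v)=-|v'|^2$, we find
\begin{equation*}
\frac{L\theta_0(v)}{(q+1)(h+\beta\rho)^q\,h}=\beta Q(\nu)-|\nu|^2+\frac{q}{1+\beta t}\Big|\eta+\beta\frac{\partial\rho(v)}h\Big|^2,
\end{equation*}
and $|\partial\rho(v)|/h\le\sqrt{2t}\,|\nu|$. For $t\le1$, the right-hand side thus differs from the fixed form
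\begin{equation*}
\beta Q(\nu)-|\nu|^2+q|\eta|^2
\end{equation*}
by $O(\sqrt t\,\|v\|^2)$, with a constant depending only on $\beta$ and $q$. This fixed form has the eigenvalue $-1$ with multiplicity $r(P)\le q-1$, and its other eigenvalues are at least $q$. The sum of its $q$ smallest eigenvalues is therefore at least $1$, which proves the claim.

\underline{Step 2.} We modify $\theta_0$ where $t$ is not small.

The function $\theta_1:=1+(t_0^{-1}+\beta)^{q+1}\rho^{q+1}$ is plurisubharmonic, and $\theta_1\ge\theta_0+1$ on $\{t\ge t_0\}$. So $\theta:=\rmax(\theta_0,\theta_1)$ equals $\theta_1$ on $\{t>t_0\}$, and it is $q$-subharmonic on $\{t<2t_0\}$ by Step 1. It is thus $q$-subharmonic on all of $\HNC$. The $P_1$-invariant function $\phi_1:=\theta-\log h$ satisfies
\begin{equation*}
\phi_1\ge h^{q+1}-\log h\ge0\qquad\text{and}\qquad\tr_q\phi_1\ge q.
\end{equation*}
The finite sum $\phi:=\sum_{\gamma\in P_1\backslash P}\phi_1\circ\gamma$ is $P$-invariant and nonnegative, and $\tr_q\phi\ge q$. We conclude by Lemma \ref{lem-potential}.
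\end{proof}

\begin{proposition}\label{prop-obstruction}
Let $\Gamma<\PU(n,1)$ be discrete and torsion-free. If $\Gamma$ contains a parabolic subgroup $P$ with $r(P)\ge q$, then $\HNC/\Gamma$ is not $q$-complete.
\end{proposition}

\begin{proof}
Suppose that $\Phi$ is an exhaustion as in the definition of $q$-completeness, and lift it to $\HNC$. By Lemma \ref{lem-rank}, it is bounded on $\Sigma$. Let $E\subset W$ be a complex subspace of dimension $q$. For $R>0$, the set
\begin{equation*}
D_R:=\{(i(R^2+1),z)\mid z\in E,\ |z|\le R\}
\end{equation*}
is a closed complex $q$-dimensional ball in $\HNC$ whose boundary lies in $\Sigma$. The Levi form of $\Phi|_{D_R}$ has a positive eigenvalue at each point, so $\Phi|_{D_R}$ has no interior maximum. At the center $p_R$ of $D_R$, we get $\Phi(p_R)\le\sup_\Sigma\Phi$. The points $p_R$ therefore project into a fixed compact subset of $\HNC/\Gamma$. On the other hand $d(p_R,\gamma_0p_R)\to0$ as $R\to\infty$, so the injectivity radius of $\HNC/\Gamma$ tends to $0$ along these points. This is a contradiction.
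\end{proof}

\subsection{Examples at the critical values}\label{ss-examples}

For $q=1$, the following two examples appear in \cite{Sar} and \cite{DK} respectively.

\begin{example}
Let $q<n$, and let $P$ be the group of all $(\Id,b,c)$ with $b\in\Z[i]^q\times\{0\}$ and $c\in\Z$. It is discrete and torsion-free, and $r(P)=q$. By \eqref{eq-siegel}, the element $\gamma=(\Id,b,c)$ satisfies $2\cosh d(o,\gamma o)=|c+i(2+|b|^2)|$. So $N(o,2\log R)$ is comparable to $R^{2q+2}$, and $\delta(P)=q+1$. The quotient $\HNC/P$ carries the strictly plurisubharmonic function $-\log h$, but it is not $q$-complete by Proposition \ref{prop-obstruction}. Theorem \ref{thm-q}-(b) thus fails at $\delta(\Gamma)=q+1$.
\end{example}

\begin{example}
Let $\Gamma$ be a torsion-free cocompact lattice of $\mathrm{SU}(q,1)$, acting on $\HNC$ through the standard inclusion $\mathrm{SU}(q,1)\subset\mathrm{SU}(n,1)$. It has no parabolic subgroup and $\delta(\Gamma)=2q$. The quotient contains the compact $q$-dimensional manifold $\mathbb{H}^q_\C/\Gamma$, so it is not $q$-complete. Theorem \ref{thm-q}-(a) thus fails at $\delta(\Gamma)=2q$.
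\end{example}

\section{Orbit counting in pinched negative curvature}\label{sec-count}

In this section $X$, $o$, $\Gamma$ and $\sigma$ are as in Theorem \ref{thm-count}. We define the function $H$, then show that very thin regions of $X$ are far apart, and finally prove the theorem.

\subsection{Gromov products, the thin part and the function $H$}

Write $(a|b)_x:=\frac12(d(x,a)+d(x,b)-d(a,b))$. As $X$ is Gromov-hyperbolic, there is $\kappa>0$ such that for all $a,b,c,x\in X$,
\begin{align}
(a|c)_x&\ge\min\{(a|b)_x,(b|c)_x\}-\kappa,\label{eq-hyp}\\
d(x,[a,b])&\le(a|b)_x+2\kappa,\label{eq-segment}
\end{align}
see \cite[Chapter III.H]{BH}. Fix $\varepsilon\in(0,1]$ smaller than the Margulis constant of $X$, and set
\begin{equation*}
S(y):=\{\gamma\in\Gamma\mid d(y,\gamma y)<\varepsilon\},\qquad m(y):=\#S(y)\ge1.
\end{equation*}
The \textit{thin part} is the open $\Gamma$-invariant set $\{m\ge2\}\subset X$. By the Margulis lemma, the stabilizer of each of its connected components is elementary, see \cite[Section 3.5]{Bow}.

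By volume comparison, there is for each $r\ge0$ a number $K(r)\ge1$ such that a closed ball of radius $r$ contains at most $K(r)$ points at mutual distances at least $\varepsilon$. For all $x,y\in X$, we then have
\begin{equation}\label{eq-pack}
\#\{\gamma\in\Gamma\mid d(x,\gamma y)\le r\}\le K(r)\,m(y).
\end{equation}
Indeed, choose in this set a maximal family $(\gamma_j)$ for which the points $\gamma_jy$ are at mutual distances at least $\varepsilon$. The family has at most $K(r)$ members, and the sets $\gamma_jS(y)$ cover the set in question.

Fix $s$ with $\delta(\Gamma)<s<\sigma$. There is a constant $C_0$ such that
\begin{equation}\label{eq-base}
N(o,R)\le C_0e^{sR}\quad\text{for all }R\ge0.
\end{equation}
We define
\begin{equation*}
H(x):=\sup_{y\in X}\ m(y)\,e^{-2sd(x,y)}.
\end{equation*}
Since $m(y)\le N(o,2d(o,y)+1)$, we have $H(o)\le C_0e^s$. Moreover $H(x)\le e^{2sd(x,x')}H(x')$ for all $x,x'$. So $H$ is finite and continuous. It is $\Gamma$-invariant, and $H\ge m\ge1$. We also set
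\begin{equation*}
D:=6\kappa+3,\qquad A:=2e^sK(D).
\end{equation*}

\subsection{A collar lemma}

The following lemma rests on a standard ping-pong argument. For other collar inequalities involving the critical exponent, see \cite{BM} and the references given there.

\begin{lemma}\label{lem-collar}
Let $y,y'$ belong to different components of the thin part, and assume that $m(y)>K(D)$ and $m(y')>K(D)$. Then
\begin{equation*}
m(y)\,m(y')\le A^2e^{2sd(y,y')}.
\end{equation*}
\end{lemma}

\begin{proof}
The segment $[y,y']$ leaves the thin part, so it contains a point $z$ with $m(z)=1$. Let
\begin{equation*}
\mathcal L:=\{g\in\Gamma\mid d(y,gy)\le2\text{ and }d(z,gz)\ge D\},
\end{equation*}
and define $\mathcal L'$ in the same way with $y'$ in place of $y$. Both sets are stable under inversion.

\underline{Step 1.} A nonempty product $g_1\cdots g_k$ whose factors lie alternately in $\mathcal L$ and $\mathcal L'$ is nontrivial.

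Let $g\in\mathcal L$ and $g'\in\mathcal L'$. Since $d(gz,y)\le d(z,y)+2$, we have $(y|gz)_z\ge D/2-1>2\kappa$, and similarly $(g'z|y')_z>2\kappa$. Two applications of \eqref{eq-hyp} give
\begin{equation*}
0=(y|y')_z\ge\min\{(y|gz)_z,\ (gz|g'z)_z,\ (g'z|y')_z\}-2\kappa,
\end{equation*}
so that $(gz|g'z)_z\le2\kappa$. The points $z_0:=z$ and $z_j:=g_1\cdots g_jz$ therefore satisfy
\begin{equation*}
d(z_j,z_{j+1})\ge D,\qquad(z_{j-1}|z_{j+1})_{z_j}=(g_j^{-1}z|g_{j+1}z)_z\le2\kappa.
\end{equation*}
We claim that $(z_0|z_{j+1})_{z_j}\le3\kappa$ for $0\le j<k$. This is clear for $j=0$. If it holds for $j-1$, then
\begin{equation*}
(z_{j-1}|z_0)_{z_j}=d(z_{j-1},z_j)-(z_0|z_j)_{z_{j-1}}\ge D-3\kappa>3\kappa.
\end{equation*}
By \eqref{eq-hyp}, the smaller of $(z_{j-1}|z_0)_{z_j}$ and $(z_0|z_{j+1})_{z_j}$ is at most $3\kappa$, so the claim holds for $j$. It follows that $d(z_0,z_{j+1})\ge d(z_0,z_j)+D-6\kappa$ for all $j$, and hence $z_k\ne z_0$.

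\underline{Step 2.} We count alternating products.

Choose $F\subset S(y)$ maximal among the subsets that contain the identity and for which the points $gz$, $g\in F$, are at mutual distances at least $D$. For every $\gamma\in S(y)$, the point $\gamma z$ is within distance $D$ of $Fz$. Since $m(z)=1$, Inequality \eqref{eq-pack} gives $m(y)\le K(D)\,\#F$. In particular $\#F\ge2$, and $G:=F\setminus\{\Id\}$ satisfies
\begin{equation*}
\#G\ge\frac{m(y)}{2K(D)}.
\end{equation*}
By construction $G\subset\mathcal L$, and $g^{-1}\tilde g\in\mathcal L$ for any two distinct elements $g,\tilde g$ of $G$. Define $G'\subset S(y')$ in the same way.

The products $g_1\cdots g_{2k}$, with $g_j\in G$ for odd $j$ and $g_j\in G'$ for even $j$, are pairwise distinct. Indeed, if two sequences $(g_j)$ and $(\tilde g_j)$ first differ at the index $j$, then
\begin{equation*}
(g_1\cdots g_{2k})^{-1}(\tilde g_1\cdots\tilde g_{2k})=g_{2k}^{-1}\cdots g_{j+1}^{-1}\,(g_j^{-1}\tilde g_j)\,\tilde g_{j+1}\cdots\tilde g_{2k}
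\end{equation*}
is nontrivial by Step 1. An element of $G$ moves $y$ by at most $1$, and an element of $G'$ moves $y$ by at most $2d(y,y')+1$. Thus
\begin{equation*}
(\#G\cdot\#G')^k\le N\big(o,\ k(2d(y,y')+2)+2d(o,y)\big).
\end{equation*}
Using \eqref{eq-base}, taking $k$-th roots and letting $k\to\infty$, we obtain $\#G\cdot\#G'\le e^{2s}e^{2sd(y,y')}$. The lemma follows from the lower bounds on $\#G$ and $\#G'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-count}}

\begin{proof}[Proof of Theorem \ref{thm-count}-(a)]
Fix $x\in X$ and $R\ge0$, and let $\mathcal O$ be the set of points of $\Gamma o$ at distance at most $R$ from $x$. The action is free, so $\#\mathcal O=N(x,R)$, and we may assume that $\mathcal O$ is nonempty. We will find a point $y$ that is close to many of the segments joining two points of $\mathcal O$, and then count these segments from one of their endpoints.

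\underline{Step 1.} Choice of the point $y$.

Set $\alpha:=(\sigma-s)/2$ and $\ell:=(\log2)/\alpha$. For $p\in\mathcal O$ and $t\ge0$, let
\begin{equation*}
\mathcal O(p,t):=\{p'\in\mathcal O\mid(p|p')_x\ge t\}.
\end{equation*}
Choose $(p,t)$ maximizing $e^{\alpha t}\,\#\mathcal O(p,t)$. The maximum exists because only the finitely many values $t=(p|p')_x$ need to be considered, and we have $t\le d(x,p)\le R$. Write $\mathcal O_0:=\mathcal O(p,t)$. Comparing with the pairs $(p,0)$ and $(p_1,t+\ell)$, we get
\begin{equation}\label{eq-max}
N(x,R)\le e^{\alpha R}\,\#\mathcal O_0,\qquad\#\mathcal O(p_1,t+\ell)\le\tfrac12\#\mathcal O_0\quad\text{for all }p_1\in\mathcal O.
\end{equation}
Call an ordered pair $(p_1,p_2)\in\mathcal O_0^2$ \textit{good} if $(p_1|p_2)_x<t+\ell$. By \eqref{eq-max}, there are at least $\frac12(\#\mathcal O_0)^2$ good pairs.

Let $y$ be the point of $[x,p]$ at distance $t$ from $x$, so that $(y|p)_x=t$. For $p_1\in\mathcal O_0$, Inequality \eqref{eq-hyp} gives $(y|p_1)_x\ge t-\kappa$, that is,
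\begin{equation*}
d(y,p_1)\le d(x,p_1)-t+2\kappa.
\end{equation*}
For a good pair, we deduce that $(p_1|p_2)_y\le(p_1|p_2)_x-t+2\kappa\le\ell+2\kappa$. With \eqref{eq-segment} and the triangle inequality, this yields
\begin{equation}\label{eq-good}
d(y,[p_1,p_2])\le\ell+4\kappa,\qquad d(p_1,p_2)\le R':=2(R-t)+4\kappa.
\end{equation}

\underline{Step 2.} An upper bound for the number of good pairs.

A good pair $(\gamma_1o,\gamma_2o)$ is determined by $g:=\gamma_1^{-1}\gamma_2$ and $\gamma_1$. By \eqref{eq-good} and \eqref{eq-base}, there are at most $C_0e^{sR'}$ possibilities for $g$. Once $g$ is fixed, \eqref{eq-good} shows that $\gamma_1^{-1}y$ is within distance $\ell+4\kappa$ of the segment $[o,go]$. This neighborhood of the segment is covered by at most $R'+1$ closed balls of radius $\ell+4\kappa+1$. By \eqref{eq-pack}, there are at most $(R'+1)K(\ell+4\kappa+1)\,m(y)$ possibilities for $\gamma_1$. Therefore
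\begin{equation*}
(\#\mathcal O_0)^2\le C_1(R+1)\,e^{2sR}\,m(y)e^{-2st}\le C_1(R+1)\,e^{2sR}H(x),
\end{equation*}
where $C_1$ does not depend on $x$ or $R$, and where we used $t=d(x,y)$. By \eqref{eq-max},
\begin{equation*}
N(x,R)\le\sqrt{C_1(R+1)H(x)}\ e^{(s+\alpha)R}.
\end{equation*}
Since $s+\alpha<\sigma$, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-count}-(b)]
To each component $T$ of the thin part, we attach the open set
\begin{equation*}
U_T:=\{x\in X\mid m(y)e^{-2sd(x,y)}>A\text{ for some }y\in T\}.
\end{equation*}
Since $A>1$, the union of these sets is $\{H>A\}$, and clearly $\gamma U_T=U_{\gamma T}$. Suppose that $x\in U_T\cap U_{T'}$ with $T\ne T'$, and let $y\in T$ and $y'\in T'$ be points given by the definition. Then $m(y)$ and $m(y')$ exceed $A>K(D)$, and
\begin{equation*}
m(y)m(y')>A^2e^{2s(d(x,y)+d(x,y'))}\ge A^2e^{2sd(y,y')},
\end{equation*}
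contradicting Lemma \ref{lem-collar}. The sets $U_T$ are thus pairwise disjoint, and each component $U$ of $\{H>A\}$ lies in exactly one of them. If $U\subset U_T$, the stabilizer of $U$ is contained in that of $T$, so it is elementary.
\end{proof}

\section{Discrete subgroups with critical exponent less than $2q$}\label{sec-proof}

We now combine the results of the three previous sections.

\begin{proof}[Proof of Theorem \ref{thm-q}]
We start with (a). The condition on parabolic subgroups is necessary by Proposition \ref{prop-obstruction}. Assume that it holds and that $\delta(\Gamma)<2q$. Choose $\sigma$ with $\delta(\Gamma)<\sigma<2q$, and let $H$, $A$ and $C$ be given by Theorem \ref{thm-count} for $X=\HNC$. The function $H$ descends to $M:=\HNC/\Gamma$. We construct the functions $f$ and $\psi$ required by Lemma \ref{lem-glue}.

Let $f:=1/u_q$. It is positive, and strictly $q$-subharmonic by Lemma \ref{lem-series}. If $H(x)\le3A$, then $N(x,R)\le C\sqrt{3A}\,e^{\sigma R}$ for all $R\ge0$. By \eqref{eq-decay}, there is a constant $c>0$ such that
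\begin{equation*}
f(x)\ge c\,e^{(2q-\sigma)d(x,\Gamma o)}\qquad\text{whenever }H(x)\le3A.
\end{equation*}
Closed balls of $M$ are compact, so $f$ exhausts $\{H\le3A\}\subset M$.

Next, choose one representative in each $\Gamma$-orbit of components of the open set $\{H>A\}\subset\HNC$. This gives an at most countable, possibly empty, family $U_1,U_2,\dots$, whose stabilizers we denote by $\Gamma_1,\Gamma_2,\dots$. As a Hermitian manifold, the open subset $\{H>A\}$ of $M$ is the disjoint union of the quotients $U_j/\Gamma_j$, and each $U_j/\Gamma_j$ is also an open subset of $\HNC/\Gamma_j$.

By Theorem \ref{thm-count}-(b), the group $\Gamma_j$ is elementary. Hence $\HNC/\Gamma_j$ has a strictly $q$-subharmonic exhaustion $\psi_j$. This follows from Proposition \ref{prop-parabolic} if $\Gamma_j$ is parabolic, and from Proposition \ref{prop-real} otherwise. Adding a constant, we arrange that $\psi_j\ge j$. Let $\psi$ be the function on $\{H>A\}\subset M$ equal to $\psi_j$ on $U_j/\Gamma_j$.

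Since $H=A$ on the boundary of $U_j$, the set $Z_j:=U_j\cap\{H\ge2A\}$ is closed in $\HNC$, and so $Z_j/\Gamma_j$ is closed in $\HNC/\Gamma_j$. For every $a\in\R$, the set $(Z_j/\Gamma_j)\cap\{\psi_j\le a\}$ is therefore compact, and it is empty when $j>a$. It follows that $\psi$ exhausts $\{H\ge2A\}\subset M$. By Lemma \ref{lem-glue}, the manifold $M$ has a strictly $q$-subharmonic exhaustion, so it is $q$-complete.

For (b), assume that $\delta(\Gamma)<q+1$. Then $\delta(\Gamma)<2q$. A parabolic subgroup $P<\Gamma$ with $r(P)\ge q$ would give $\delta(\Gamma)\ge\delta(P)\ge q+1$ by Lemma \ref{lem-rank}. So there is no such subgroup, and (a) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-stein}-(a)]
If $\delta(\Gamma)<2$, then $\HNC/\Gamma$ is $1$-complete by Theorem \ref{thm-q}-(b), and hence Stein by Grauert's theorem.
\end{proof}

\begin{remark}
The strict inequality $\delta(\Gamma)<2$ is needed in \eqref{eq-decay}, and our argument does not classify the non-Stein quotients with $\delta(\Gamma)=2$. Subsection \ref{ss-examples} gives two kinds of examples: cocompact complex Fuchsian groups, and parabolic groups of complex rank one. By \cite[Theorem 5]{Sar}, the first kind accounts for all quotients with $\delta(\Gamma)=2$ that contain a compact subvariety of positive dimension. We do not know whether there are further non-Stein examples at this exponent.
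\end{remark}

\begin{thebibliography}{CMW23}

\bibitem[AG62]{AG} A. Andreotti and H. Grauert. Th\'eor\`emes de finitude pour la cohomologie des espaces complexes. \textit{Bull. Soc. Math. France}, 90:193--259, 1962.

\bibitem[BH99]{BH} M. R. Bridson and A. Haefliger. \textit{Metric spaces of non-positive curvature}. Springer, 1999.

\bibitem[BM19]{BM} F. Balacheff and L. Merlin. A curvature-free $\log(2k-1)$ theorem. arXiv:1909.06124.

\bibitem[Bow95]{Bow} B. H. Bowditch. Geometrical finiteness with variable negative curvature. \textit{Duke Math. J.}, 77:229--274, 1995.

\bibitem[BS76]{BS} D. Burns and S. Shnider. Spherical hypersurfaces in complex manifolds. \textit{Invent. Math.}, 33:223--246, 1976.

\bibitem[Che08]{Che08} B.-Y. Chen. Properly discontinuous actions on bounded domains. arXiv:0804.0493.

\bibitem[Che13]{Che13} B.-Y. Chen. Discrete groups and holomorphic functions. \textit{Math. Ann.}, 355:1025--1047, 2013.

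\bibitem[CMW23]{CMW} C. Connell, D. B. McReynolds and S. Wang. The natural flow and the critical exponent. arXiv:2302.12665.

\bibitem[DK20]{DK} S. Dey and M. Kapovich. A note on complex-hyperbolic Kleinian groups. \textit{Arnold Math. J.}, 6:397--406, 2020. arXiv:2001.04012.

\bibitem[Gra58]{Gra} H. Grauert. On Levi's problem and the imbedding of real-analytic manifolds. \textit{Ann. of Math.}, 68:460--472, 1958.

\bibitem[Mie22]{Mie} C. Miebach. On quotients of bounded homogeneous domains by unipotent discrete groups. arXiv:2202.10283.

\bibitem[Sar26]{Sar} W. Sarem. Holomorphic functions on geometrically finite quotients of the ball. \textit{J. \'Ec. polytech. Math.}, 13:321--348, 2026. Statements are numbered as in arXiv:2411.16620, version dated December 27, 2025.

\bibitem[Wu84]{Wu} H. Wu. On certain K\"ahler manifolds which are $q$-complete. In \textit{Complex analysis of several variables}, Proc. Sympos. Pure Math. 41, pages 253--276. Amer. Math. Soc., 1984.

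\end{thebibliography}
\end{document}
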